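\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\Nil}{\mathrm{Nil}}

\title[Geography of geometrically decomposable $4$-manifolds]{The geography of geometrically decomposable aspherical $4$-manifolds and the symplectic Bogomolov--Miyaoka--Yau line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Di Cerbo and Golla proved that geometrically decomposable aspherical $4$-manifolds satisfy $\chi\geq 3|\sigma|$. We show that this inequality and the congruence $\chi\equiv\sigma \pmod 2$ are the only restrictions: every admissible pair is realized by infinitely many non-geometric manifolds. At every point of the half-line
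\[
\chi=3\sigma>0
\]
our examples are symplectic. This gives non-K\"ahler symplectic $4$-manifolds on the Bogomolov--Miyaoka--Yau line. Finally, we prove that every geometrically decomposable aspherical $4$-manifold on this half-line has a symplectic finite cover, and that it carries an Einstein metric only if it is complex-hyperbolic.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}\label{Sintro}

In terms of the Euler number $\chi$ and the signature $\sigma$, the Bogomolov--Miyaoka--Yau inequality $c_1^2\leq 3c_2$ for surfaces of general type reads $\chi\geq3\sigma$. By Yau's theorem~\cite{Yau77}, equality holds only for compact ball quotients. The inequality is conjectured to persist for symplectic $4$-manifolds of non-negative Kodaira dimension~\cite[Problem~4.90]{BKR26}. A companion problem, recorded for instance in T.-J.~Li's survey~\cite[Section~4.4]{Li15}, concerns the equality case.

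\begin{question}\label{Qbmy}
Is there a closed non-K\"ahler symplectic $4$-manifold with $\chi=3\sigma>0$?
\end{question}

The same inequality appears in a different setting. A closed $4$-manifold $M$ is \emph{geometrically decomposable}, in the sense of Hillman~\cite[Chapter~7]{Hil02}, if cutting it along a closed two-sided hypersurface $S$, possibly empty or disconnected, leaves pieces diffeomorphic to finite-volume geometric manifolds with their ends truncated. The main theorem of Di Cerbo and Golla~\cite[Theorem~1.2]{DG} states that
\[
\chi(M)\geq 3|\sigma(M)|
\]
if $M$ is oriented, aspherical, and geometrically decomposable, and that some non-geometric manifolds with $\sigma\neq0$ attain equality. Their extremal examples have signature divisible by $4$.

Our first result turns their theorem into a complete solution of the geography problem for this class, and answers Question~\ref{Qbmy}.

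\begin{theorem}\label{Tgeography}
Let $a,b\in\IZ$. There is a closed, oriented, geometrically decomposable aspherical $4$-manifold with $\chi=a$ and $\sigma=b$ if and only if
\begin{equation}\label{Eregion}
a\geq 3|b|\qquad\text{and}\qquad a\equiv b \pmod 2.
\end{equation}
Each such pair is realized by infinitely many homotopy types, none of which contains a geometric manifold. If $a=3b>0$, these examples can be chosen to be symplectic, to have non-K\"ahler fundamental group, and not to be homotopy equivalent to any compact complex surface.
\end{theorem}

Thus Yau's characterization of the equality case fails for symplectic $4$-manifolds at every value of the Chern numbers, starting with $(c_1^2,c_2)=(9,3)$.

The examples in Theorem~\ref{Tgeography} use specific pieces and carefully chosen gluing maps. Our second result says that, up to finite covers, neither choice matters.

\begin{theorem}\label{Tequality}
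Let $M$ be a closed, oriented, geometrically decomposable aspherical $4$-manifold with $\chi(M)=3\sigma(M)>0$. Then:
\begin{enumerate}
\item some finite cover of $M$ carries a symplectic form inducing its orientation;
\item $M$ admits an Einstein metric if and only if it is a closed complex-hyperbolic manifold.
\end{enumerate}
\end{theorem}

Di Cerbo and Golla asked whether their extremal examples admit Einstein metrics, and pointed out that, by work of LeBrun~\cite{LeB95}, a suitable non-zero Seiberg--Witten invariant would rule this out~\cite[Section~1]{DG}. Theorem~\ref{Tequality} provides such an invariant on a finite cover, and answers their question for all extremal manifolds of non-zero signature. Note that these manifolds satisfy the strict Hitchin--Thorpe inequality $2\chi>3|\sigma|$.

Unlike compact ball quotients, our symplectic examples contain symplectic tori of square zero, so they can be used in symplectic sums. This fills the whole region of non-negative signature allowed by the conjectural inequality.

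\begin{theorem}\label{Tsymplectic}
If $a\geq 3b\geq0$ and $a+b\equiv0\pmod4$, then there is a closed aspherical symplectic $4$-manifold with $\chi=a$ and $\sigma=b$.
\end{theorem}

The congruence here is necessary, as it holds for all closed almost-complex $4$-manifolds.

Let us comment on earlier work. The idea of gluing complex-hyperbolic pieces to pieces with geometry $\IF^4$ in order to attain equality is from~\cite{DG}, where the pairs $(2n,0)$ and some further families are also realized. The pairs $(3n,n)$ are realized by geometric manifolds, namely covers of the Cartwright--Steger surface~\cite{CS10}. Outside the decomposable class, Capovilla's preprint~\cite{Cap25} describes aspherical manifolds with $\chi=\sigma>0$, which violate the Hitchin--Thorpe inequality. They are built from cusped ball quotients, torus bundles, and a third kind of piece; we do not use that work. Our symplectic forms combine Thurston's construction~\cite{Thu76} with an explicit instance of the gluing of weak fillings to concave caps; see~\cite{ET98,Eli04,MNW13}. The proof of Theorem~\ref{Tequality} borrows Hempel's use of congruence covers~\cite{Hem87}, the deformation argument behind generic vanishing~\cite{GL87}, and M.~Hall's device of completing partial covers~\cite{Hal49}.

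Throughout, manifolds are smooth, and (co)homology has real coefficients unless we say otherwise.

\section{Symplectic forms on unions of ball quotients and torus bundles}\label{Sforms}

In this section, we give a homological criterion for the existence of a symplectic form. We first recall some facts about nilmanifolds.

Let $N=\Lambda\backslash\Nil$, where $\Lambda$ is a lattice in the $3$-dimensional Heisenberg group. We call a form on $N$ \emph{invariant} if it lifts to a left-invariant form. The closed invariant $1$-forms make up a plane $V\cong H^1(N)$. If $\alpha$ is an invariant $1$-form that is not closed, then $\alpha\wedge d\alpha$ is a volume form, $d\alpha\wedge\lambda=0$ for all $\lambda\in V$, and
\begin{equation}\label{EH2}
V\longrightarrow H^2(N),\qquad \lambda\longmapsto[\alpha\wedge\lambda]
\end{equation}
is an isomorphism. Any other choice of $\alpha$ is of the form $k\alpha+\lambda$, and multiplies $\alpha\wedge d\alpha$ by $k^2$. So the orientation defined by $\alpha\wedge d\alpha$ does not depend on $\alpha$.

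A diffeomorphism between such manifolds is homotopic to an affine one by Mal'cev's theorem, and hence isotopic to it by Waldhausen's theorem~\cite{Wal68}. Affine maps preserve invariant forms. \emph{We therefore always take gluing maps between nilmanifolds to be affine.}

We use two kinds of pieces. A \emph{ball piece} is a truncated quotient $Y$ of $\IH^2(\IC)$ by a non-uniform torsion-free lattice in $PU(2,1)$ whose cusp groups are unipotent, \emph{with its complex orientation}. Consider the Siegel domain $\{u:=\operatorname{Im}w-|z|^2>0\}$, with $z=x+iy$. Up to scale, its K\"ahler form is
\[
-dd^c\log u=d(t\alpha),\qquad t=1/u,\quad \alpha=d\operatorname{Re}w+2(x\,dy-y\,dx).
\]
After rescaling $t$ and $\alpha$, each cusp removed from $Y$ is therefore $(0,1]\times N$, attached to $Y$ at $t=1$, with K\"ahler form $d(t\alpha)$ for an invariant form $\alpha$. In particular, $Y$ always induces the orientation $-\alpha\wedge d\alpha$ on its boundary. Hence two boundary components of ball pieces are never glued to each other in an oriented manifold (compare~\cite[Section~5]{DG}).

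A \emph{fibred piece} is the total space of a $T^2$-bundle $\pi\colon X\to B$ over a compact, connected, orientable surface with non-empty boundary. We require the monodromy to lie in $SL_2(\IZ)$ and to be unipotent and non-trivial along each boundary circle. Either orientation of $X$ is allowed. Each boundary component of $X$ is a nilmanifold, on which $\pi$ is a map to $\IR/\IZ$ with differential $\mu\in V$.

\begin{proposition}\label{Pcriterion}
Let $M$ be a closed oriented $4$-manifold obtained by gluing ball pieces and fibred pieces along their boundary components. If the fibre of each fibred piece is non-zero in $H_2(M)$, then $M$ has a symplectic form that induces its orientation and makes the fibres symplectic.
\end{proposition}

\begin{proof}
Insert a neck $[0,1]\times N$ at each gluing. On each neck fix a non-closed invariant $1$-form $\alpha$, taking the one given by the K\"ahler form if the neck is adjacent to a ball piece. The fibration of a fibred piece extends as a product over the adjacent necks. A neck may thus carry two different fibrations.

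Choose $c\in H^2(M)$ that is non-zero on the fibre $F$ of each fibred piece. Orient $F$ so that $\langle c,F\rangle>0$, and then orient the base compatibly with $M$.

\emph{Step 1: a closed form that is positive on the fibres.} By~\eqref{EH2}, we can represent $c$ by a form $\eta_0$ which, on a product neighbourhood of each neck, equals $\alpha\wedge\lambda$ for some $\lambda\in V$. In such a neighbourhood, the tangent planes $\ker\mu\subset TN$ of a fibration are spanned by two invariant vector fields, on which $\eta_0$ is constant. Since $\langle c,F\rangle>0$, the form $\eta_0$ is positive on these fibres.

Let $\pi\colon X\to B$ be a fibred piece. Cover $B$ by a collar $U_0$ of $\partial B$, over which $\eta_0$ is fibrewise positive, and by discs $U_1,\dots,U_k$ in the interior. Put $\beta_0=0$. For $i\geq1$, choose a $1$-form $\beta_i$ on $\pi^{-1}(U_i)\cong U_i\times T^2$ such that $\eta_0+d\beta_i$ is the pull-back of a positive area form on $T^2$. Given a subordinate partition of unity $\{\rho_i\}$, replace $\eta_0$ on $X$ by
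\[
\eta_0+\sum_i d\big((\rho_i\circ\pi)\beta_i\big).
\]
On each fibre this is a convex combination of positive area forms. Doing this for all fibred pieces gives a closed form $\eta$ on $M$ that is positive on all fibres and equals $\alpha\wedge\lambda$ on each neck.

\emph{Step 2: a closed form for each piece.} For a ball piece $Y$, let $\omega_Y$ be the K\"ahler form on $Y$. Extend it by $d(f(t)\alpha)$ over the adjacent necks and by zero elsewhere. Here $Y$ is attached at $t=1$, and $f$ is a non-decreasing function with $f=0$ near $0$, $f(t)=t$ near $1$, and $ff'>0$ on $[\frac13,1]$.

For a fibred piece $X$, enlarge its base by the collars corresponding to the adjacent necks. Choose a non-negative $2$-form on the enlarged base that is rotation-invariant on these collars, vanishes near the new boundary, and is positive on $B$ and on the two thirds of each collar closest to $B$. Let $\omega_X$ be its pull-back, extended by zero. If both ends of a neck are attached to $X$, we add the two contributions.

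\emph{Step 3: non-degeneracy.} For $R>0$, consider the closed form
\[
\omega=\eta+R\sum_Y\omega_Y+R\sum_X\omega_X.
\]
On a ball piece, $\omega^2=R^2\omega_Y^2+O(R)$. On a fibred piece, $\omega^2=\eta^2+2R\,\eta\wedge\omega_X$, where $\eta\wedge\omega_X>0$. By compactness, $\omega^2>0$ on all pieces when $R$ is large.

On a neck we have
\[
\omega=\alpha\wedge\lambda+R\,(f'\,dt\wedge\alpha+f\,d\alpha)+R\,\tau.
\]
Here $\tau=dt\wedge\mu_t$, with $\mu_t\in V$, is the contribution of the adjacent fibred pieces, and $f\equiv0$ if no ball piece is adjacent. Using $d\alpha\wedge\lambda=d\alpha\wedge\mu_t=0$, we find
\[
\boxed{\omega^2=2R^2ff'\,dt\wedge\alpha\wedge d\alpha+2R\,\eta\wedge\tau.}
\]
Both summands are non-negative. The first is positive on the two thirds of the neck closest to a ball piece, and the second on the two thirds closest to a fibred piece. Hence $\omega^2>0$ on the whole neck. Finally, $\omega$ agrees with $\eta$ on the fibres of each fibred piece.
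\end{proof}

\section{Non-geometric $4$-manifolds with prescribed $\chi$ and $\sigma$}\label{Sgeography}

The goal of this section is to prove Theorem~\ref{Tgeography}. We use the following more precise form of the inequality of Di Cerbo and Golla. It combines~\cite[Theorem~7.2]{Hil02} with~\cite[Proposition~3.3 and Lemmas~3.4--3.6]{DG}; the geometric case is due to Wall and Kotschick~\cite{Wal86,Kot92}.

\begin{theorem}[Hillman; Di Cerbo--Golla]\label{TDG}
Let $M$ be a closed, oriented, aspherical $4$-manifold with a geometric decomposition. Let $\chi_+$ (respectively, $\chi_-$) be the sum of the Euler numbers of the $\IH^2(\IC)$-pieces that carry the complex (respectively, the opposite) orientation. Then
\[
3\sigma(M)=\chi_+-\chi_-,\qquad \chi(M)\geq\chi_++\chi_-.
\]
If one piece has geometry $\IH^2(\IC)$ or $\IF^4$, then every piece has one of these two geometries, and $\chi(M)=\chi_++\chi_-$.
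\end{theorem}

Pieces with these two geometries are aspherical and have aspherical, $\pi_1$-injective boundary components. By Whitehead's theorem~\cite{Whi39}, any union of them is aspherical.

For $e\geq1$, let $N_e$ be the circle bundle over $T^2$ that is the oriented boundary of the exterior of a torus of self-intersection $-e$. Then $H_1(N_e)\cong H_1(T^2)$ contains the lattice $H_1(T^2;\IZ)$. Every element of $SL_2(\IZ)$ preserves the Euler class, so it lifts to an orientation-preserving diffeomorphism of $N_e$. Such diffeomorphisms therefore act transitively on the primitive vectors of this lattice.

Let $W$ be a compact oriented $4$-manifold whose boundary components are of the form $\pm N_e$. A \emph{marking} of $W$ is a class in $H_2(W,\partial W)$ whose boundary is a primitive vector on each boundary component. Whenever we glue a component $N_e$ of a marked manifold to a component $-N_e$ of another, \emph{we choose the gluing map so that the two primitive vectors cancel}. By the Mayer--Vietoris sequence, the union then has a marking that restricts to the given ones.

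\begin{lemma}\label{LH}
There is a marked ball piece $H$ with $\chi(H)=1$ whose boundary consists of four copies of $N_1$.
\end{lemma}

\begin{proof}
We use Hirzebruch's example. Let $\zeta=e^{\pi i/3}$ and $A=(\IC/\IZ[\zeta])^2$. The four elliptic curves
\[
\{w=0\},\qquad\{z=0\},\qquad\{w=z\},\qquad\{w=\zeta z\}
\]
meet only at the origin. After blowing up the origin they become disjoint curves of self-intersection $-1$. Their complement is a ball quotient with Euler number $1$, having this blow-up as its toroidal compactification~\cite{Hir84,Hol86}; see also~\cite{DS18}. Let $H$ be its truncation.

The meridians of the four curves vanish in $H_1(\partial H)$, so $H_1(H)\cong H_1(A)$. The vectors
\[
\delta_1=(-1-\zeta,0),\qquad\delta_2=(0,-\zeta),\qquad\delta_3=(1,1),\qquad\delta_4=(\zeta,\zeta^2)
\]
in $H_1(A;\IZ)=\IZ[\zeta]^2$ are primitive classes on the four curves, in the order listed. Their sum is zero, because $1-\zeta+\zeta^2=0$. Hence $(\delta_1,\dots,\delta_4)\in H_1(\partial H)$ is the boundary of a class in $H_2(H,\partial H)$.
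\end{proof}

Next, let $G<SL_2(\IZ)$ be a torsion-free subgroup of finite index all of whose parabolic elements are unipotent. The truncation $X_G$ of $(\IZ^2\rtimes G)\backslash\IF^4$ is a fibred piece over the truncation of $G\backslash\IH^2$. The monodromy at a cusp of width $e$ is conjugate in $SL_2(\IZ)$ to $\left(\begin{smallmatrix}1&\pm e\\0&1\end{smallmatrix}\right)$, with the same sign at all cusps. So, if the cusp widths are $e_1,\dots,e_k$, we can orient $X_G$ so that
\[
\partial X_G=-N_{e_1}\sqcup\dots\sqcup-N_{e_k}.
\]
The zero section is a marking of $X_G$, since each of its boundary circles maps with degree one to a boundary circle of the base. It meets each fibre once. We need three groups.
\begin{enumerate}
\item[(i)] The principal congruence subgroup $G_0=\Gamma(3)$. It uniformizes a four-punctured sphere, and its cusp widths are $(3,3,3,3)$.
\item[(ii)] The group $G_1=\Gamma_0(9)\cap\Gamma_1(3)$. It is conjugate to $G_0$ by $\operatorname{diag}(3,1)$, so it is torsion-free with unipotent parabolic elements. Since $\pm G_1=\Gamma_0(9)$, its cusp widths are $(1,1,1,9)$.
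\item[(iii)] The kernel $G_2$ of the homomorphism $G_0\to\IZ/3\IZ$ that sends the loops around the four punctures to $1,1,-1,-1$. Its cusp widths are $(9,9,9,9)$.
\end{enumerate}
Gluing four copies of $X_{G_1}$ to $-X_{G_2}$ along the cusps of width $9$, we obtain a connected marked manifold $Q$. It is a union of $\IF^4$-pieces, and its boundary consists of twelve copies of $-N_1$.

\begin{proof}[Proof of Theorem~\ref{Tgeography}]
The conditions~\eqref{Eregion} are necessary by Theorem~\ref{TDG} and Poincar\'e duality. Conversely, assume~\eqref{Eregion}. Reversing the orientation if needed, we may suppose $b\geq0$. The numbers
\[
r=\frac{a+3b}2,\qquad s=\frac{a-3b}2
\]
are non-negative integers. For $j\geq1$, take $r$ copies of $H$, $s$ copies of $-H$, $b+j$ copies of $Q$, and $j$ copies of $-Q$. There are $4r+12j$ boundary components of type $N_1$ and $4s+12(b+j)$ of type $-N_1$. These numbers agree, so we can pair the components up.

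We can do so in such a way that the graph of the pairing is connected. Indeed, all its vertices have valence at least four, so each of its components contains a cycle. Given two components, pick an edge on a cycle in each and exchange their ends of type $-N_1$; this merges the two components.

Let $M_j$ be the resulting closed, connected, oriented manifold, glued compatibly with the markings. It is geometrically decomposable and aspherical, and Theorem~\ref{TDG} gives
\[
\chi(M_j)=r+s=a,\qquad \sigma(M_j)=\frac{r-s}3=b.
\]
Moreover, $b_1(M_j)$ is at least the first Betti number of the graph, which is $10j+3r-s-b+1$. So the $M_j$ represent infinitely many homotopy types.

\emph{The examples are not geometric.} The group $\pi_1(M_j)$ contains a non-abelian free group and a lattice in $\Nil$. On the other hand, the fundamental group of a closed aspherical geometric $4$-manifold is of one of three types~\cite[Chapters~7--9]{Hil02}. It is virtually solvable, or it is the fundamental group of a closed non-positively curved manifold, or (for $\widetilde{\mathbb{SL}}\times\IE^1$) it is virtually a central extension of a hyperbolic surface group. Groups of the first type contain no non-abelian free group. In the other two types every nilpotent subgroup is virtually abelian: in the second by the solvable subgroup theorem, and in the third because a central extension of a cyclic group is abelian. So $M_j$ is not homotopy equivalent to a closed geometric manifold.

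From now on, let $a=3b>0$.

\emph{The examples are symplectic.} Since $s=0$, the manifold $M_j$ is a union of ball pieces and fibred pieces. Its marking is a class in $H_2(M_j)$ that has intersection number $\pm1$ with the fibre of each fibred piece. These fibres are therefore non-zero in homology, and Proposition~\ref{Pcriterion} applies.

\emph{The examples are neither K\"ahler nor complex.} We use the following theorem of Gromov and Schoen~\cite{GS92}; see also~\cite{Py25}. If a K\"ahler group acts minimally, without fixing a vertex or an end, on a simplicial tree that is not a line, then the action factors through a surjection onto a cocompact Fuchsian group.

Consider the action of $\pi_1(M_j)$ on the Bass--Serre tree of the geometric decomposition. It is cocompact, and each edge group has infinite index in the adjacent vertex groups, so the hypotheses hold. The action is faithful, because distinct cusp subgroups of $\pi_1(H)$ intersect trivially. Since Fuchsian groups do not contain $\IZ^2$, the group $\pi_1(M_j)$ is not K\"ahler. Finally, a compact complex surface homotopy equivalent to $M_j$ would have $c_1^2=2a\pm3b>0$. It would then be projective~\cite[Theorem~IV.6.2]{BHPV04}, which we have just excluded.
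\end{proof}

\begin{remark}
There is a symplectic example with $(\chi,\sigma)=(3,1)$ and only two pieces. The homomorphism
\[
H_1(A;\IZ)\to\IZ/3\IZ,\qquad (z_1+z_2\zeta,\,w_1+w_2\zeta)\mapsto z_1-z_2-w_1
\]
is surjective on each of the four elliptic curves and vanishes on each $\delta_i$. The associated triple cover $H'$ of $H$ is therefore a marked ball piece bounded by four copies of $N_3$, and $H'\cup X_{G_0}$ is symplectic by Proposition~\ref{Pcriterion}.

Here the signature can be checked by Novikov additivity alone. The piece $H'$ is the exterior of four disjoint negative curves in an Abelian surface blown up three times, so $\sigma(H')=-3+4=1$. The piece $X_{G_0}$ is the exterior of the four $I_3$ fibres of the Hesse fibration on a rational elliptic surface, so $\sigma(X_{G_0})=-8+4\cdot2=0$.
\end{remark}

\section{Finite covers of $4$-manifolds with $\chi=3\sigma>0$}\label{Scovers}

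In this section, we prove Theorem~\ref{Tequality}. Let $M$ be as in its statement, and assume until the final proof that the hypersurface $S$ is non-empty. By Theorem~\ref{TDG}, all pieces have geometry $\IH^2(\IC)$ or $\IF^4$. There is at least one piece of the first type, and all of these have the complex orientation. We look for a finite cover of $M$ to which Proposition~\ref{Pcriterion} applies.

We first recall the structure of the pieces; see~\cite[Chapters~7 and~13]{Hil02} and~\cite{Wal86}. The fundamental group $\Gamma$ of a piece is a finitely generated real linear group. Either it is a lattice in the isometry group of $\IH^2(\IC)$, which we view in its adjoint representation, or it is a lattice in $\IR^2\rtimes SL_2^{\pm}(\IR)<GL_3(\IR)$. In the latter case $\Gamma\cap\IR^2\cong\IZ^2$, and the linear part of $\Gamma$ has finite index in $GL_2(\IZ)$.

In both cases, the unipotent elements of a peripheral subgroup $P<\Gamma$ form a lattice $\Lambda$ in $\Nil$. The quotient $P/\Lambda$ is finite and acts faithfully on $\Lambda/Z(\Lambda)\cong\IZ^2$. So $\Lambda$ is the largest nilpotent normal subgroup of $P$, and it is the same from both sides of $S$. We write $\Lambda^p$ for the subgroup generated by all $p$-th powers in $\Lambda$.

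\begin{lemma}\label{Lcongruence}
Let $\Gamma$ be the fundamental group of a piece, and let $\gamma\in\Gamma\setminus\{1\}$. For every sufficiently large prime $p$, there is a normal subgroup $\Gamma_p<\Gamma$ of finite index such that $\gamma\notin\Gamma_p$, the corresponding cover is a ball piece or a fibred piece, and
\begin{equation}\label{Elevel}
\Gamma_p\cap P=\Lambda^p\quad\text{for every peripheral subgroup }P.
\end{equation}
\end{lemma}

\begin{proof}
It is enough to consider one subgroup $P$ in each of the finitely many conjugacy classes. The group $\Lambda$ has generators $x,y,z$, with $z$ generating the centre and $[x,y]=z^e$ for some $e\geq1$.

Take the $\IQ$-algebra generated by the matrix entries of $\Gamma$. Invert a non-zero entry of $\gamma-I$, and one of $z-I$ for each $P$. The quotient of this finitely generated algebra by a maximal ideal is a number field. Restricting scalars, we obtain a representation $\rho\colon\Gamma\to GL_d(\IZ[1/m])$ such that $\rho(\gamma)\neq I$, $\rho(z)\neq I$, and $\rho(\Lambda)$ is unipotent.

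Let $\hat x,\hat y,\hat z$ be the logarithms of $\rho(x),\rho(y),\rho(z)$. Then $[\hat x,\hat y]=e\hat z\neq0$, and $\hat z$ commutes with $\hat x$ and $\hat y$. So these three rational matrices are linearly independent, and they remain so modulo all large primes $p$. Moreover,
\[
\log\rho(x^iy^jz^k)=i\hat x+j\hat y+\Big(k+\frac{eij}2\Big)\hat z.
\]
For $p>d$, the logarithm of a unipotent matrix and the exponential of a nilpotent one are given by polynomials with $p$-integral coefficients. Hence, for large $p$, the kernel $K$ of the reduction of $\rho$ modulo $p$ contains $x^iy^jz^k$ if and only if $p$ divides $i$, $j$, and $k$. Thus $K\cap\Lambda\subset\Lambda^p$. The opposite inclusion follows from $\log\rho(g^p)=p\log\rho(g)$. Also, $\gamma\notin K$ for large $p$.

If $g\in K\cap P$, then $[g,\Lambda]\subset K\cap\Lambda=\Lambda^p$. So $g$ acts on $\Lambda/Z(\Lambda)$ by a matrix of finite order that is the identity modulo $p$. For $p\geq3$ this matrix is the identity, and so $g\in\Lambda$. Hence $K$ satisfies~\eqref{Elevel}.

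In the complex-hyperbolic case, let $\Gamma_p=K\cap PU(2,1)$. In the $\IF^4$ case, let $\Gamma_p$ consist of the elements of $K$ whose linear part lies in the principal congruence subgroup of level $p$ of $SL_2(\IZ)$. That subgroup is torsion-free, and its parabolic elements are unipotent. In both cases $\Gamma_p$ still contains each $\Lambda^p$, and it has all the required properties.
\end{proof}

\begin{lemma}\label{Lassemble}
Fix a prime $p$ and, for each piece of $M$, a finite regular cover whose group satisfies~\eqref{Elevel}. Then $M$ has a finite connected cover whose pieces are copies of the given covers.
\end{lemma}

\begin{proof}
Let $D$ be a common multiple of the degrees, and take enough copies of each cover to reach total degree $D$. Consider a component of $S$, with fundamental group $P$. Over each of its two sides lie $D/[P:\Lambda^p]$ boundary components, and each of them is the cover associated with $\Lambda^p$. Glue them in pairs by isomorphisms of covers, and take a connected component.
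\end{proof}

By these two lemmas, we may replace $M$ by a finite cover and assume that its geometric pieces are ball pieces and fibred pieces. Call a component of $S$ \emph{removable} if it has fibred pieces on both sides and the two fibrations on it have the same fibres.

Orient the fibres of each fibred piece, and let $S_0$ be the union of the removable components along which the two orientations disagree. Cut two copies of $M$ along $S_0$, reverse the fibre orientations in the second copy, and reglue crosswise. Passing to a component of this double cover, we may assume $S_0=\varnothing$.

Now cut $M$ only along the non-removable components of $S$. We call the resulting manifolds the \emph{parts} of $M$. Each part is either a ball piece or a union of $\IF^4$-pieces that is itself a fibred piece; we call the latter a \emph{block}. The monodromy group of a block has finite index in $SL_2(\IZ)$. All these properties pass to finite covers of $M$, whose parts are the components of the preimages of the parts of $M$.

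\begin{lemma}\label{Lextension}
Let $W$ be a compact oriented $4$-manifold. A class $c\in H^2(\partial W)$ extends to $W$ if and only if $\langle c\cup\xi,[\partial W]\rangle=0$ for all $\xi\in H^1(W)$. If $W$ is a block, this holds whenever $c$ takes the same value on the oriented fibre in every boundary component.
\end{lemma}

\begin{proof}
The first claim follows from the exact sequence of $(W,\partial W)$ and the duality between $H^3(W,\partial W)$ and $H^1(W)$. If $\pi\colon W\to B$ is a block, its monodromy fixes no non-zero class in $H^1(T^2)$. So each $\xi\in H^1(W)$ equals $\pi^*\xi_0$ for some $\xi_0\in H^1(B)$, and the pairing is $\pm\langle c,F\rangle\langle\xi_0,[\partial B]\rangle=0$.
\end{proof}

For ball pieces we need Hodge theory. A ball piece $Y$ has a smooth projective toroidal compactification $\overline Y$, with an elliptic curve $E_C$ for each boundary component $C$ of $Y$; see~\cite{Mok12}. The meridian of $E_C$ vanishes in $H_1(C)$. Hence the restriction $H^1(Y)\to H^1(C)$ is identified with $H^1(\overline Y)\to H^1(E_C)$. Viewing real classes as real parts of holomorphic $1$-forms makes this a complex-linear map to a complex line.

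\begin{lemma}\label{Lcyclic}
Let $C_1,C_2$ be distinct boundary components of a ball piece $Y$, and suppose that $H^1(Y)\to H^1(C_1)\oplus H^1(C_2)$ is onto. Then there is a surjection $\xi\colon\pi_1(Y)\to\IZ$, vanishing on $\pi_1(C_1)$, with the following property. For every large prime $q$, the $q$-fold cyclic cover $Y_q$ defined by $\xi$ induces an isomorphism $H^1(Y)\to H^1(Y_q)$.
\end{lemma}

\begin{proof}
Write $E_i=E_{C_i}$. By assumption, there is a holomorphic $1$-form $\theta$ on $\overline Y$ whose pull-back vanishes on $E_1$ but not on $E_2$. If a holomorphic $1$-form $\phi$ satisfies $\theta\wedge\phi=0$, then $\phi\in\IC\theta$. Otherwise, by the Castelnuovo--de Franchis theorem~\cite[Section~IV.5]{BHPV04}, $\theta$ would be pulled back by a holomorphic map to a curve of genus at least two. Such a map is constant on $E_2$, which is a contradiction.

We claim that the kernel of the cup product with $[\theta]$ on $H^1(\overline Y;\IC)$ is $\IC[\theta]$. Suppose that $\theta\wedge(\phi+\bar\psi)$ is exact, with $\phi$ and $\psi$ holomorphic. By the Hodge decomposition, $\theta\wedge\phi=0$ and $\theta\wedge\bar\psi$ is exact. The first condition gives $\phi\in\IC\theta$. The second gives $\int\theta\wedge\psi\wedge\bar\theta\wedge\bar\psi=0$, so $\theta\wedge\psi=0$ and $\psi\in\IC\theta$. But $i\theta\wedge\bar\theta$ pairs positively with a K\"ahler class, so it is not exact. Hence $\psi=0$, proving the claim.

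The kernel of $H^1(\overline Y;\IC)\to H^1(E_1;\IC)$ is defined over $\IQ$. Inside it, consider the non-zero classes $\xi$ such that the cup product with $\xi$ on $H^1(\overline Y;\IC)$ has kernel of dimension at most one. They form a Zariski open set, which contains $[\theta]$. This set therefore contains a rational class, and hence a primitive integral class $\xi$.

Let $\Pi=\pi_1(\overline Y)$. For $s\in\IC^*$, let $\IC_s$ be the $\Pi$-module given by the character $s^{\xi}$. Its $1$-cocycles are the maps $u\colon\Pi\to\IC$ with
\begin{equation}\label{Ecocycle}
u(gh)=u(g)+s^{\xi(g)}u(h).
\end{equation}
A finite presentation of $\Pi$ identifies them with the kernel of a matrix with entries in the principal ideal domain $\IC[s^{\pm1}]$. Over this ring the kernel is a direct summand, say of rank $k$. For all but finitely many $s$, the space of cocycles has dimension $k$.

A basis of the summand gives $k$ families $u_s$ of cocycles whose values $u_1\in H^1(\Pi;\IC)$ are linearly independent. Differentiating~\eqref{Ecocycle} at $s=1$ yields
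\[
\dot u(gh)-\dot u(g)-\dot u(h)=\xi(g)u_1(h).
\]
So $\xi\cup u_1$ vanishes in $H^2(\Pi;\IC)$, and hence in $H^2(\overline Y;\IC)$. By the choice of $\xi$, we get $k\leq1$. For $s\neq1$ the coboundaries already form a line, so $H^1(\Pi;\IC_s)=0$ for all but finitely many $s$.

If $q$ is a large prime, no non-trivial $q$-th root of unity is among the exceptions. The unramified cyclic cover $\overline Y_q\to\overline Y$ then satisfies
\[
H^1(\overline Y_q;\IC)=\bigoplus_{s^q=1}H^1(\Pi;\IC_s)=H^1(\overline Y;\IC).
\]
Since $\overline Y_q$ is the toroidal compactification of $Y_q$, the lemma follows.
\end{proof}

The next lemma detects the fibre of a block from the other side of one of its boundary components.

\begin{lemma}\label{Ldetect}
Let $C$ be a boundary component of a part $W$ of $M$. Suppose that a block lies on the other side of $C$, and let $F\subset C$ be a fibre of that block. Then there are a finite cover of $M$, a part $W'$ of it lying over $W$, and a class $c\in H^2(W')$ such that:
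\begin{enumerate}
\item[(a)] $c$ vanishes on each boundary component of $W'$ that does not lie over $C$;
\item[(b)] $c$ is non-zero on some component of the preimage of $F$.
\end{enumerate}
\end{lemma}

Note that (a) and (b) are preserved by pulling back to further finite covers.

\begin{proof}
Suppose first that $W$ is a block. Since $C$ is not removable, the two fibrations on $C$ are given by non-proportional elements of $V$. So $F$ and the fibre $F_W$ of $W$ are independent in $H_2(C)$. Choose a class on $C$ that is non-zero on $F$ and zero on $F_W$, and take the zero class on the rest of $\partial W$. By Lemma~\ref{Lextension}, it extends to $W'=W$.

Now let $W$ be a ball piece, with fundamental group $\Gamma$. Choose a non-trivial element $\gamma=[[g_1,g_2],g_3]\in\Gamma$. Lemmas~\ref{Lcongruence} and~\ref{Lassemble} give a finite cover $M_1\to M$ with a piece $Y$ that covers $W$ regularly, with $\gamma$ non-trivial in the deck group. Since $\pi_1(C)$ is two-step nilpotent, it does not surject onto this deck group. So $Y$ has two distinct boundary components $C_1,C_2$ over $C$. Let $J$ be the image of
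\begin{equation}\label{Erestriction}
H^1(Y)\longrightarrow H^1(C_1)\oplus H^1(C_2).
\end{equation}

Assume first that~\eqref{Erestriction} is not onto. Let $F_i\subset C_i$ be a lift of $F$, and let $\mu_i\in H^1(C_i)$ be its Poincar\'e dual. It is non-zero, as $F_i$ is a fibre of a fibration over the circle. The classes $(\mu_1,0)$ and $(0,\mu_2)$ span the target over $\IC$, and $J$ is a proper complex subspace. So one of them, say $(\mu_1,0)$, is not in $J$. By Poincar\'e duality, some class in $H^2(C_1\sqcup C_2)$ annihilates $J$ and is non-zero on $F_1$. Extend it by zero to $\partial Y$, and then to $Y$ by Lemma~\ref{Lextension}. The result satisfies (a) and (b).

Assume now that~\eqref{Erestriction} is onto, and take $\xi$ and a large prime $q$ as in Lemma~\ref{Lcyclic}. The preimage of $C_1$ in $Y_q$ consists of $q$ copies of $C_1$. Every class in $H^1(Y_q)$ is pulled back from $Y$, so it has the same restriction to all of them. The previous paragraph thus applies to $Y_q$ and two of these copies, and gives a class on $Y_q$ satisfying (a) and (b).

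It remains to find a finite cover of $M$ with a piece that covers $Y_q$. Apply Lemma~\ref{Lcongruence} with the prime $q$ to all geometric pieces of $M_1$. For the piece $Y$, intersect the resulting subgroup with the kernel of $\xi$ modulo $q$. This kernel contains all $q$-th powers, so~\eqref{Elevel} still holds, and Lemma~\ref{Lassemble} provides the cover.
\end{proof}

The classes given by Lemma~\ref{Ldetect} need not fit together around a block. We make them fit by a product construction.

\begin{proposition}\label{Pfibre}
Let $X$ be a block of $M$. There is a finite cover $\widehat M\to M$ in which some lift of the fibre of $X$ is non-zero in $H_2(\widehat M)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{Ldetect} on the other side of each boundary component of $X$. Let $M'\to M$ be a finite regular cover that factors through all the resulting covers. Let $X'$ be a block of $M'$ over $X$, with oriented fibre $F'$ and boundary components $\partial_1X',\dots,\partial_kX'$.

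For each $i$, the image of $\partial_iX'$ in $\partial X$ is glued to a boundary component $C_i$ of some part of $M$. (The $C_i$ need not be distinct.) Over this part there is a part $W_i$ of $M'$ with a class $c_i\in H^2(W_i)$ satisfying (a) and (b) for $C_i$. Let $A_i$ be the set of boundary components of $W_i$ lying over $C_i$. Since $M'\to M$ is regular, for each $v\in A_i$ a deck transformation gives a diffeomorphism $g_{i,v}\colon\partial_iX'\to v$ that covers the gluing map of $M$. Set
\[
d_i(v)=\langle c_i,g_{i,v}(F')\rangle.
\]
All lifts to $v$ of the fibre of $X$ are parallel, so by (b) the function $d_i$ is not identically zero.

For each $\mathbf v=(v_1,\dots,v_k)\in A_1\times\dots\times A_k$, take a copy $X_{\mathbf v}$ of $X'$. For each $i$ and each tuple $(v_j)_{j\neq i}$, take a copy of $W_i$, equipped with the class
\[
\Big(\prod_{j\neq i}d_j(v_j)\Big)c_i.
\]
Using $g_{i,v_i}$, glue $\partial_iX_{\mathbf v}$ to the boundary component $v_i$ of the copy of $W_i$ labelled by $(v_j)_{j\neq i}$. No boundary component is used twice. The class induced on $\partial_iX_{\mathbf v}$ takes the value
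\[
d(\mathbf v)=\prod_{j=1}^kd_j(v_j)
\]
on the fibre. This is independent of $i$, so by Lemma~\ref{Lextension} these classes extend over $X_{\mathbf v}$. We now have a class on each of the copies, and they agree along all gluings. By (a), they vanish on all unglued boundary components.

We complete this configuration to a cover of $M$. Add further copies of parts of $M'$, with the zero class, until every part of $M'$ occurs the same number of times. Consider a non-removable component of $S$. The same number of boundary components lies over each of its two sides, and each gluing made so far has used one from each side. So the remaining ones can be glued in pairs, again by deck transformations.

The result is a finite, possibly disconnected, cover of $M$. By the Mayer--Vietoris sequence, it carries a degree-two class that restricts to the given class on every part. Choose $\mathbf v$ with $d(\mathbf v)\neq0$, and let $\widehat M$ be the component containing $X_{\mathbf v}$.
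\end{proof}

We can now put everything together.

\begin{proof}[Proof of Theorem~\ref{Tequality}]
If $S=\varnothing$, then by Theorem~\ref{TDG} the manifold $M$ is complex-hyperbolic, with the complex orientation. It is then Einstein, and it has a K\"ahler cover of degree at most two. So let $S\neq\varnothing$. We have to show that $M$ has a symplectic finite cover and no Einstein metric. For both claims we may pass to a finite cover, so we may assume that $M$ is divided into parts as above.

Let $\widetilde M\to M$ be a finite regular cover that factors through the covers given by Proposition~\ref{Pfibre} for all blocks of $M$. For each block, some lift of its fibre is non-zero in $H_2(\widetilde M)$, because it maps with non-zero degree onto a torus that is non-zero in homology. The deck group permutes the lifts transitively, so they are all non-zero. By Proposition~\ref{Pcriterion}, $\widetilde M$ is symplectic. This proves (1).

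Ball pieces are never adjacent, so $\widetilde M$ contains a block. Its fibre is a non-zero class of square zero. Thus $b^-(\widetilde M)\geq1$ and $b^+(\widetilde M)=b^-(\widetilde M)+\sigma(\widetilde M)\geq2$. By Taubes's theorem~\cite{Tau94}, the Seiberg--Witten invariant of the canonical spin$^c$ structure of $\widetilde M$ is $\pm1$.

LeBrun~\cite{LeB95} proved that a closed Einstein $4$-manifold with $\chi=3\sigma>0$, which has an almost-complex structure with odd Seiberg--Witten invariant, is complex-hyperbolic up to scale. So an Einstein metric on $M$ would lift to a negatively curved metric on $\widetilde M$. This contradicts Preissmann's theorem, since $\pi_1(\widetilde M)$ contains $\IZ^2$. This proves (2).
\end{proof}

\section{Aspherical symplectic $4$-manifolds with non-negative signature}\label{Ssums}

In this last section, we move away from the line $\chi=3\sigma$ by taking symplectic sums.

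\begin{proof}[Proof of Theorem~\ref{Tsymplectic}]
Write $a=3b+4k$ with $k\geq0$. Let $Z=\Sigma_2\times\Sigma_{k+1}$, where $\Sigma_g$ is the closed oriented surface of genus $g$. Then $\chi(Z)=4k$ and $\sigma(Z)=0$, which settles the case $b=0$.

If $b\geq1$, let $M$ be one of the symplectic manifolds with $(\chi,\sigma)=(3b,b)$ from Section~\ref{Sgeography}. If $k=0$ we are done, so assume $k\geq1$. Let $F\subset M$ be a fibre in the interior of a fibred piece. By Proposition~\ref{Pcriterion}, it is a symplectic torus of square zero.

Let $T=\gamma\times\gamma'\subset Z$ be a product of non-separating simple closed curves. This is a homologically essential Lagrangian torus of square zero, so it becomes symplectic after a small perturbation of the product form~\cite[Lemma~1.6]{Gom95}. After rescaling, we can form the symplectic sum of $M$ and $Z$ along $F$ and $T$~\cite[Theorem~1.4]{Gom95}. It has $\chi=3b+4k$ and $\sigma=b$.

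By Whitehead's theorem, it remains to check that the exteriors of $F$ and $T$ are aspherical with $\pi_1$-injective boundary. For $F$, we only remove a disc from the base of one fibred piece. So the exterior is still a union of aspherical pieces with aspherical, $\pi_1$-injective boundary components.

For $T$, let $\gamma\times[-1,1]\subset\Sigma_2$ be an annular neighbourhood of $\gamma$, and let $\Sigma^\circ$ be the closure of its complement. The exterior of $T$ is the union of $\Sigma^\circ\times\Sigma_{k+1}$ and $\gamma\times L$, where $L$ is the exterior of the knot $\{0\}\times\gamma'$ in $[-1,1]\times\Sigma_{k+1}$. This knot is homotopically essential, so it lies in no ball, and $L$ is irreducible. The surfaces $\{\pm1\}\times\Sigma_{k+1}$ are incompressible in $L$. So is the boundary torus, because $L$ is irreducible and is not a solid torus. Hence both $\Sigma^\circ\times\Sigma_{k+1}$ and $\gamma\times L$ are aspherical with aspherical, $\pi_1$-injective boundary components, and the same is true of their union.
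\end{proof}

\begin{thebibliography}{BHPV04}

\bibitem[BHPV04]{BHPV04} W.~Barth, K.~Hulek, C.~Peters, and A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[BKR26]{BKR26} R.~\.I.~Baykur, R.~C.~Kirby, and D.~Ruberman, \emph{K3: a new problem list in low-dimensional topology}, Amer. Math. Soc., 2026.

\bibitem[Cap25]{Cap25} P.~Capovilla, \emph{Aspherical 4-manifolds with positive Euler characteristic and their geography}, arXiv:2511.15577.

\bibitem[CS10]{CS10} D.~I.~Cartwright and T.~Steger, \emph{Enumeration of the 50 fake projective planes}, C. R. Math. Acad. Sci. Paris \textbf{348} (2010), 11--13.

\bibitem[DG23]{DG} L.~F.~Di Cerbo and M.~Golla, \emph{The signature of geometrically decomposable aspherical $4$-manifolds}, arXiv:2306.15501.

\bibitem[DS18]{DS18} L.~F.~Di Cerbo and M.~Stover, \emph{Classification and arithmeticity of toroidal compactifications with $3\bar c_2=\bar c_1^2=3$}, Geom. Topol. \textbf{22} (2018), 2465--2510.

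\bibitem[Eli04]{Eli04} Y.~Eliashberg, \emph{A few remarks about symplectic filling}, Geom. Topol. \textbf{8} (2004), 277--293.

\bibitem[ET98]{ET98} Y.~Eliashberg and W.~P.~Thurston, \emph{Confoliations}, University Lecture Series 13, Amer. Math. Soc., 1998.

\bibitem[Gom95]{Gom95} R.~E.~Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995), 527--595.

\bibitem[GL87]{GL87} M.~Green and R.~Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. \textbf{90} (1987), 389--407.

\bibitem[GS92]{GS92} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992), 165--246.

\bibitem[Hal49]{Hal49} M.~Hall, Jr., \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. \textbf{67} (1949), 421--432.

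\bibitem[Hem87]{Hem87} J.~Hempel, \emph{Residual finiteness for $3$-manifolds}, Combinatorial group theory and topology, Ann. of Math. Stud. 111, Princeton Univ. Press, 1987, 379--396.

\bibitem[Hil02]{Hil02} J.~A.~Hillman, \emph{Four-manifolds, geometries and knots}, Geom. Topol. Monogr. 5, 2002.

\bibitem[Hir84]{Hir84} F.~Hirzebruch, \emph{Chern numbers of algebraic surfaces: an example}, Math. Ann. \textbf{266} (1984), 351--356.

\bibitem[Hol86]{Hol86} R.-P.~Holzapfel, \emph{Chern numbers of algebraic surfaces: Hirzebruch's examples are Picard modular surfaces}, Math. Nachr. \textbf{126} (1986), 255--273.

\bibitem[Kot92]{Kot92} D.~Kotschick, \emph{Remarks on geometric structures on compact complex surfaces}, Topology \textbf{31} (1992), 317--321.

\bibitem[LeB95]{LeB95} C.~LeBrun, \emph{Einstein metrics and Mostow rigidity}, Math. Res. Lett. \textbf{2} (1995), 1--8.

\bibitem[Li15]{Li15} T.-J.~Li, \emph{Kodaira dimension in low dimensional topology}, arXiv:1511.04831.

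\bibitem[MNW13]{MNW13} P.~Massot, K.~Niederkr\"uger, and C.~Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. \textbf{192} (2013), 287--373.

\bibitem[Mok12]{Mok12} N.~Mok, \emph{Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume}, Perspectives in analysis, geometry, and topology, Progr. Math. 296, Birkh\"auser, 2012, 331--354.

\bibitem[Py25]{Py25} P.~Py, \emph{Lectures on K\"ahler groups}, Princeton Univ. Press, 2025.

\bibitem[Tau94]{Tau94} C.~H.~Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994), 809--822.

\bibitem[Thu76]{Thu76} W.~P.~Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. \textbf{55} (1976), 467--468.

\bibitem[Wal68]{Wal68} F.~Waldhausen, \emph{On irreducible $3$-manifolds which are sufficiently large}, Ann. of Math. \textbf{87} (1968), 56--88.

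\bibitem[Wal86]{Wal86} C.~T.~C.~Wall, \emph{Geometric structures on compact complex analytic surfaces}, Topology \textbf{25} (1986), 119--153.

\bibitem[Whi39]{Whi39} J.~H.~C.~Whitehead, \emph{On the asphericity of regions in a $3$-sphere}, Fund. Math. \textbf{32} (1939), 149--166.

\bibitem[Yau77]{Yau77} S.-T.~Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977), 1798--1799.

\end{thebibliography}

\end{document}
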